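\documentclass[11pt,letterpaper]{article}
\usepackage{times,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\lle}{\preccurlyeq}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\hat}{\widehat}

\begin{document}

\title{Kac-Moody Multiple Dirichlet Series over a Number Field: Cubic Gauss Sums}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the multiple Dirichlet series over $\Q(\sqrt{-3})$ built from cubic Gauss sums on the complete graph with $r$ vertices. Its type is affine $\tilde{A}_2$ for $r=3$ and indefinite for $r\geq 4$. For every $r$ we continue it, unconditionally, past its principal pole. In the affine case this crosses the convexity boundary. As a consequence, Patterson's bias holds against every divisor function $\tau_r$, with a complete main term and a power saving.
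\end{abstract}

\section{Introduction}

Let $\omega=e^{2\pi i/3}$. The subject of this paper is the series
\begin{equation}\label{series}
Z_r(s_1,\ldots,s_r)=\sum_{\substack{n_1,\ldots,n_r\in\Z[\omega]\\ n_i\equiv 1 \bmod 3}}
\frac{g(n_1)\cdots g(n_r)}{\N n_1^{s_1}\cdots \N n_r^{s_r}}\prod_{i<j}\overline{\left(\frac{n_i}{n_j}\right)},
\end{equation}
where $\N$ is the norm, $(\frac{\,\cdot\,}{\,\cdot\,})$ is the cubic residue symbol, and $g$ is the normalized cubic Gauss sum. Every two variables are joined by a symbol, so the Dynkin diagram is a complete graph. The cases $r=1,2$ have finite type $A_1$, $A_2$, and belong to the theory of metaplectic Eisenstein series \cite{P,BB}. The triangle is the affine diagram $\tilde{A}_2$, and all larger complete graphs are indefinite.

Whitehead \cite{W} constructed the quadratic series of type $\tilde{A}_n$ over $\F_q(t)$. He pointed to two further directions: passing to Gauss sums of higher order, and proving continuation over number fields, which he regarded as extremely difficult. The function field theory has since advanced a great deal; see \cite{DPP,SW} and, for moments of L-functions, \cite{BDPW}. Over number fields, Lee and Zhang \cite{LZ} continue Kac-Moody series by functional equations and convexity. Such arguments stop short of the poles that produce main terms. For the fourth moment of quadratic L-functions and the second moment of quadratic twists of a modular form, both affine problems, the asymptotics of Shen-Stucky \cite{SS} and Li \cite{Li} save powers of a logarithm.

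The obstruction is easy to see in $Z_3$. The terms with $\N(n_1n_2n_3)\asymp X$ should have a main term of size about $X^{5/6}$. Consider the range where each $n_i$ has norm about $X^{1/3}$, which is the direction of the imaginary root. The sum over any one variable has length $X^{1/3}$ and conductor $X^{2/3}$, so no functional equation shortens it. Even square root cancellation in that variable gives only $X^{5/6}$, and Heath-Brown's cubic large sieve \cite{HB2} gives the same. In this sense the convexity boundary is $\Re(s_1+s_2+s_3)=5/2$, and the principal pole $s_1=s_2=s_3=5/6$ lies on it.

Our main result, Theorem \ref{main}, continues $Z_r$ past this pole for all $r$. It says that in these series $g(n)$ may be replaced, with a power saving, by
\begin{equation}\label{bias}
c_*\,\mu^2(n)\N n^{-1/6},\qquad c_*=\frac{(2\pi)^{2/3}}{3\Gamma(2/3)}.
\end{equation}

The closest earlier work concerns the bias \eqref{bias} on the primes, conjectured by Patterson. After the upper bounds of \cite{HP,HB2}, Dunn and Radziwi\l\l\ \cite{DR} proved the conjecture under the generalized Riemann hypothesis. They treat the range of three equal factors with an upper bound sieve, which does not save a power. A recent preprint of OpenAI \cite{O} states the conjecture unconditionally. We have seen only its abstract and use nothing from it; its bilinear estimates may overlap with those of Section 4. To our knowledge, no power saving for $Z_r$ with $r\geq 3$ has appeared, even conditionally.

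The new step is to use Patterson's bias as an approximate identity. The sum $\sum_{\N c\asymp K} \overline{g(c)}\left(\frac{a}{c}\right)$ is close to a multiple of $g(a)$ for most $a$, as soon as $K$ slightly exceeds $\N a^{1/2}$. We substitute it for the Gauss sum at one vertex of the triangle. Poisson summation at that vertex then cancels every remaining Gauss sum and also removes the opposite edge, because the symbol has order three. What is left is a mean value of cubic L-functions, which the large sieve bounds with room to spare. Two other ideas are borrowed. The identification of the bias with the cubes in the Poisson dual comes from \cite{DR}. Enlarging a family by powers of primes before applying Poisson summation follows \cite{HB1,Li}; we understand that amplification by perfect powers also figures in OpenAI's work on zero-free half-planes.

The result has definite limits. We gain a thin strip, far from the expected natural boundary, and have not tried to optimize its width. We work with the series \eqref{series} itself, without the correction factors needed for exact functional equations. The method depends on the order being three, and it does not give a power saving for the fourth moment of quadratic L-functions.

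After the preliminaries, the argument takes three steps. Section 3 converts correlations of Gauss sums into moments of L-functions. Section 4 uses this to treat every range of the variables except the one with three factors near $X^{1/3}$, and so reduces all the indefinite cases to an affine one. Section 5 treats that range.

To illustrate, take $r=3$ and let $W$ be smooth with compact support in $(0,\infty)$. The theorem gives
\begin{equation}
\sum_{n\equiv 1 \bmod 3}\tau_3(n)g(n)W\!\left(\frac{\N n}{X}\right)=X^{5/6}\left(a_2\log^2X+a_1\log X+a_0\right)+O(X^{5/6-\delta})
\end{equation}
for some $\delta>0$, with
\begin{equation}
a_2=\frac{c_*}{2}\left(\frac{2\pi}{9\sqrt3}\right)^3\prod_{p\nmid 3}\left(1+\frac{3}{\N p}\right)\left(1-\frac1{\N p}\right)^3\int_0^\infty W(x)x^{-1/6}\,dx.
\end{equation}
The constant $a_0$ is already below the reach of the convexity bound.

\section{Notation and Preliminaries}

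Let $\OO=\Z[\omega]$ and $\lambda=\sqrt{-3}$, and let $\zeta$ be the zeta function of $\Q(\omega)$. An element of $\OO$ is \emph{primary} if it is $1$ modulo $3$. The letters $a,b,c,d,e,f,h,l,m,n,v$ denote primary elements, $p$ denotes a primary prime, and $k,t,u$ denote arbitrary elements of $\OO$. A star restricts a sum to squarefree elements. We write $\tau_r(n)$ for the number of factorizations $n=n_1\cdots n_r$, and $\hat W(s)=\int_0^\infty W(x)x^{s-1}dx$.

Throughout, $X$ is large and all lengths are at most a fixed power of $X$. The notation $A\lle B$ means $A\ll_\varepsilon X^\varepsilon B$ for every $\varepsilon>0$. When complex variables $s_i$ are present, it also allows a fixed power of $1+\sum|s_i|$. Constants may depend on $r$ and on the weight functions. Put $\sigma=\frac12+\frac1{\log X}$.

Let $\chi_n(u)=\left(\frac un\right)$ and $\check e(z)=e^{2\pi i(z+\bar z)}$. Cubic reciprocity reads $\chi_n(m)=\chi_m(n)$. The Gauss sum
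\[
g(n)=\N n^{-1/2}\sum_{x \bmod n}\chi_n(x)\check e(x/n)
\]
satisfies, for all $m$ and $n$,
\begin{equation}\label{twisted}
|g(n)|=\mu^2(n),\qquad g(mn)=g(m)g(n)\overline{\chi_n(m)}.
\end{equation}
Thus the coefficient in \eqref{series} is $g(n_1\cdots n_r)$. Set
\[
\rho(a)=\prod_{p\mid a}\left(1+\frac1{\N p}\right),\qquad \kappa=\frac{\pi c_*}{4\sqrt3\,\zeta(2)}.
\]
Our only metaplectic input is the following theorem of Patterson \cite{P} and Heath-Brown and Patterson \cite{HP}. See also \cite[\S 3]{BY} for the bound and \cite{DR} for the constant.

\begin{prop}\label{patterson}
For squarefree $a$, the series $F_a(s)=\sum_b g(ab)\N b^{-s}$ is holomorphic in $\Re s>1/2$, except for a simple pole at $s=5/6$ with residue $\kappa\,\N a^{-1/6}\rho(a)^{-1}$. For $\Re s\geq 1/2+\varepsilon$,
\[
(s-\tfrac56)F_a(s)\ll_\varepsilon \N a^{1/4+\varepsilon}(1+|s|)^{O(1)}.
\]
\end{prop}

The series $c_*\sum_b\mu^2(ab)\N(ab)^{-1/6}\N b^{-s}$ has the same residue at $5/6$. By Mellin inversion, for squarefree $a$ and $W\in C_c^\infty(0,\infty)$,
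\begin{equation}\label{typeone}
\sum_b g(ab)W(\N b/B)-\kappa\,\hat W(\tfrac56)\frac{B^{5/6}}{\N a^{1/6}\rho(a)}\lle B^{1/2}\N a^{1/4}.
\end{equation}

We also need two large sieve inequalities. The first is Heath-Brown's \cite[Theorem 2]{HB2}:
\begin{equation}\label{cubicsieve}
\sideset{}{^*}\sum_{\N m\leq M}\Big|\sideset{}{^*}\sum_{\N n\leq Y}x_n\chi_n(m)\Big|^2\ll_\varepsilon (MY)^\varepsilon\big(M+Y+(MY)^{2/3}\big)\sum|x_n|^2.
\end{equation}
The second is the classical inequality in $\OO$ \cite{Hu}:
\begin{equation}\label{classicalsieve}
\sum_{\N m\leq M}\ \sum_{\substack{\chi \bmod m\\ \text{primitive}}}\Big|\sum_{\N n\leq Y}x_n\chi(n)\Big|^2\ll (M^2+Y)\sum|x_n|^2.
\end{equation}

Each nonzero $u$ factors uniquely as $u_0u_1u_2^2u_3^3$, where $u_0$ is a unit times a power of $\lambda$, the other $u_i$ are primary, and $u_1u_2$ is squarefree. Put $q(u)=\N(u_1u_2)$ and
\[
L(s,u)=\sum_n\chi_n(u)\N n^{-s},\qquad L_Y(s,u)=\sum_{\N n\leq Y}\chi_n(u)\N n^{-s}.
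\]
Up to Euler factors at $3u_3$, the first is a Hecke L-function whose conductor has norm $\asymp q(u)$. If $u$ is not a cube, it is entire, and convexity gives $L(s,u)\lle q(u)^{1/4}$ on $\Re s=\sigma$.

A \emph{polynomial of length $Y$} is a function $P(u)=\sum_{\N n\leq Y}x_n\chi_n(u_1u_2^2)$ with $x_n\lle \N n^{-1/2}$, where $x_n$ may depend on $u_0$ and $u_3$. An example is $L_Y(s,u)$ with $\Re s=\sigma$. Lengths multiply when polynomials are multiplied, and trivially $P(u)\lle Y^{1/2}$.

\begin{lemma}\label{means}
Let $U,Y,Z\geq1$ and $\Re s=\sigma$, and let $P$ be a polynomial of length $Y$. With all sums restricted to $0<\N u\leq U$,
\begin{align}
\sum_{\N(u_2u_3)\geq Z}|P(u)|^2&\lle U+U^{1/3}Y+Z^{-1/3}(UY)^{2/3},\label{meana}\\
\sum_{q(u)\geq Z}|P(u)|^2&\lle Z^{2/3}U^{4/3}+(UY)^{2/3}+Z^{-1/3}U^{1/3}Y,\label{meanb}\\
\sum_{u\text{ not a cube}}|L(s,u)P(u)|^2&\lle UY^{2/3}+U^{2/3}Y,\label{meanc}\\
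\sum_{u\text{ not a cube}}|L(s,u)|^6&\lle U^{5/3}.\label{meand}
\end{align}
\end{lemma}

\begin{proof}
At the cost of logarithms, fix $u_0$ and dyadic ranges $U_i\leq \N u_i<2U_i$. Let $U_+$ and $U_-$ be the larger and smaller of $U_1,U_2$. Then
\[
U_+U_-^2U_3^3\leq U_1U_2^2U_3^3\leq U.
\]
We claim that on such a block
\begin{align}
\sum|P(u)|^2&\lle U_3U_-\big(U_++Y+(U_+Y)^{2/3}\big),\label{blockone}\\
\sum|P(u)|^2&\lle U_3\big((U_+U_-)^2+Y\big).\label{blocktwo}
\end{align}
Writing $n=n_0n_1^2$ with $n_0$ squarefree and using the triangle inequality in $n_1$ reduces both claims to squarefree $n$, at the cost $\sum\N n_1^{-1}\lle1$. For \eqref{blockone}, fix $u_3$ and the shorter of $u_1,u_2$, and apply \eqref{cubicsieve} to the other. For \eqref{blocktwo}, fix $u_3$ and apply \eqref{classicalsieve} to the distinct primitive characters $\chi_{u_1}\overline{\chi_{u_2}}$.

Now \eqref{meana} follows from \eqref{blockone} and the inequalities
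\[
U_3U_-U_+\leq U,\qquad U_3U_-\leq \Big(\frac{UU_-}{U_+}\Big)^{1/3},\qquad U_3U_-U_+^{2/3}\leq \frac{U^{2/3}}{(U_2U_3)^{1/3}}.
\]
These also give \eqref{meanb} when $U_+/U_-\geq Z$. Otherwise use \eqref{blocktwo}, with
\[
U_3(U_+U_-)^2\leq U^{4/3}(U_+/U_-)^{2/3},\qquad U_3\ll (U/Z)^{1/3}.
\]

The approximate functional equation \cite[Theorem 5.3]{IK}, with its cutoff separated by Mellin inversion, gives $L(s,u)\lle 1+\int|P_y(u)|\,dy$ for the non-cubes in a block. Here $y$ runs over a set of measure $\lle1$, and $P_y$ is a polynomial of length $\lle (U_+U_-)^{1/2}$. By H\"older's inequality we may therefore apply \eqref{blockone} with length $Y(U_+U_-)^{1/2}$ for \eqref{meanc}, and with length $(U_+U_-)^{3/2}$ for \eqref{meand}. The resulting bounds are
\begin{align*}
U_3\big(U_+U_-+YU_+^{1/2}U_-^{3/2}+Y^{2/3}U_+U_-^{4/3}\big)&\ll U^{2/3}Y+UY^{2/3},\\
U_3\big(U_+U_-+U_+^{3/2}U_-^{5/2}+U_+^{5/3}U_-^2\big)&\ll U^{5/3}.\qedhere
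\end{align*}
\end{proof}

\section{Poisson Summation and Mean Values}

Replacing $g(n_1\cdots n_r)$ by \eqref{bias} turns $Z_r$ into the Euler product
\[
Z_r^0(s_1,\ldots,s_r)=c_*\prod_p\Big(1+\sum_{i=1}^r\N p^{-s_i-1/6}\Big).
\]
This is $\prod_i\zeta(s_i+\frac16)$ times a product which converges absolutely for $\Re s_i>1/3$. We can now state the main theorem.

\begin{theorem}\label{main}
Let $r\geq1$ and $\delta=10^{-6}/r$. Then $Z_r-Z_r^0$ extends holomorphically to a neighborhood of the region $\Re s_1,\ldots,\Re s_r\geq \frac56-\delta$, with polynomial growth in vertical strips. For every $W\in C_c^\infty(0,\infty)$,
\begin{equation}\label{asymptotic}
\sum_n\tau_r(n)g(n)W\!\left(\frac{\N n}X\right)=\operatorname*{Res}_{s=5/6}\Big(Z_r^0(s,\ldots,s)\hat W(s)X^s\Big)+O(X^{5/6-\delta}).
\end{equation}
The residue is $X^{5/6}$ times a polynomial in $\log X$, of degree exactly $r-1$ if $\hat W(5/6)\neq0$.
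\end{theorem}

The proof concerns smoothed pieces of $Z_r$. A \emph{product sequence} with lengths $B_1,\ldots,B_j\geq1$ is a sequence
\[
\beta(b)=\mu^2(b)\sum_{b=b_1\cdots b_j}\ \prod_{i=1}^jW_i(\N b_i/B_i),
\]
where $j\leq r$ and the $W_i$ are smooth and supported in $[\frac14,1]$. Its total length is $B=B_1\cdots B_j$. We call $\beta$ \emph{unbiased} if $\hat W_i(5/6)=0$ for every $i$. For any primary $h$, squarefree or not, put
\[
G_\beta(h)=\sum_b\beta(b)g(b)\overline{\chi_b(h)}.
\]
By \eqref{twisted}, $g(a)G_\beta(a)=\sum_b\beta(b)g(ab)$.

Let $\Phi$ be smooth and compactly supported on $[0,\infty)$. For two product sequences $\beta,\gamma$, a primary element $d$, and $H\geq1$, define the correlation
\begin{equation}\label{correlation}
I=\sum_h\Phi(\N h/H)\,G_\beta(dh)\overline{G_\gamma(dh)}.
\end{equation}

\begin{lemma}\label{poisson}
There is a function $\Psi$ depending only on $\Phi$, with $z\mapsto\Psi(|z|^2)$ Schwartz on $\C$, such that
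\begin{align}\label{dual}
I=H\sum_{(bc,d)=1}\frac{\beta(b)\overline{\gamma(c)}}{\N(bc)^{1/2}}&\sum_{ef=(b,c)}\mu(f)\N e\nonumber\\
&\times\sum_{e^2f\mid u}\psi(u)\,\chi_{b'}(d^2u)\overline{\chi_{c'}(d^2u)}\,\Psi\!\left(\frac{H\N u}{\N(bc)}\right).
\end{align}
Here $b'=b/(b,c)$ and $c'=c/(b,c)$, and $\psi(u)=\check e(u/3\lambda)$ is periodic modulo $3$.
\end{lemma}

\begin{proof}
Fix squarefree $b,c$ prime to $d$. Put $m=(b,c)$ and $n=b'c'$, and let $\xi=\overline{\chi_{b'}}\chi_{c'}$, a primitive character modulo $n$. By \eqref{twisted},
\[
g(b)\overline{g(c)}\,\overline{\chi_b(dh)}\chi_c(dh)=g(b')\overline{g(c')}\,\xi(mdh)\sum_{f\mid(m,h)}\mu(f).
\]
Write $h=fh_1$ and $m=ef$, and apply Poisson summation to $h_1$ modulo $3n$. The lattice dual to $3n\OO$ is $(3\lambda n)^{-1}\OO$. The primary classes modulo $3n$ are $n+3y$, with $y$ modulo $n$, and
\[
\sum_{y \bmod n}\xi(3y)\,\check e\!\left(\frac{k(n+3y)}{3\lambda n}\right)=\psi(k)\,\xi(3\lambda)\,\overline{\xi(k)}\sum_{y \bmod n}\xi(y)\check e(y/n).
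\]
We have $\xi(3\lambda)=1$, since $3\lambda=(-\lambda)^3$. By the Chinese remainder theorem and reciprocity, the last sum is $\N n^{1/2}\,\overline{g(b')}g(c')$. So the Gauss sums cancel, and the contribution of $f$ is
\[
\frac{\mu(f)H}{\N f\,\N n^{1/2}}\sum_k\psi(k)\,\xi(def^2)\overline{\xi(k)}\,\Psi\!\left(\frac{H\N k}{\N(fn)}\right),
\]
where $\Psi(|z|^2)$ is a rescaled Fourier transform of $\Phi(|z|^2)$. Since $\xi$ is cubic, $\xi(def^2)=\overline{\xi(d^2e^2f)}$. Finally put $u=e^2fk$, and note that $\psi(u)=\psi(k)$ and $\N(bc)=\N(ef)^2\,\N n$.
\end{proof}

\begin{prop}\label{transfer}
Let $\beta$ be unbiased, with lengths $B_1,\ldots,B_j$ and total length $B$. Let $\gamma$ have lengths $B_{j+1},\ldots,B_J$ and total length $C$. Put
\[
U=\N d^2\,BC/H.
\]
For each non-cube $u$ and each $i\leq J$, let $\Lambda_i(\cdot,u)$ be either $L(\cdot,u)$ or $L_{B_i}(\cdot,u)$; the choice may depend on $u$. Then, for any fixed $\varepsilon>0$,
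\begin{align*}
I\lle H(BC)^{1/2}&+H^{2/3}B^{1/3}C^{5/6}\\
&+H\int_{\Re s_i=\sigma}\ \sum_{\substack{\N u\leq X^\varepsilon U\\ u\text{ not a cube}}}\ \prod_{i=1}^J|\Lambda_i(s_i,u)|\ \Omega(s)\,|ds|,
\end{align*}
where $\Omega(s)\geq0$ decays faster than any power of $|s|$, uniformly in all the lengths.
\end{prop}

\begin{proof}
We divide \eqref{dual} into three parts. The frequency $u=0$ occurs only when $b=c$, and contributes $\lle H(BC)^{1/2}$.

Next consider the terms where $d^2u=t^3\neq0$. Each such $u$ comes from three values of $t$. Let $m=(b,c)$, and let $d_*$ be the least primary element whose cube is divisible by $d^2$. The conditions on $t$ are $d_*m\mid t$ and $(t,b'c')=1$, regardless of the factorization $m=ef$. Moreover $\psi(u)=\psi(t^3)$, and
\[
\sum_{ef=m}\mu(f)\N e=\N m\prod_{p\mid m}(1-\N p^{-1}).
\]
There is a constant $\kappa_\Phi$ such that, uniformly for $T>0$,
\[
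\frac13\sum_{t\neq0}\psi(t^3)\Psi\big((\N t/T)^3\big)=\kappa_\Phi T+O(1).
\]
This follows from Poisson summation for $T\geq1$ and is trivial for $T<1$. Multiplying $t$ by a primary element does not change $\psi(t^3)$. We may therefore remove the condition $(t,b'c')=1$ by M\"obius inversion and apply this formula. The errors total
\[
\lle H(BC)^{-1/2}\sum_{\N b\leq B}\sum_{\N c\leq C}\N((b,c))\lle H(BC)^{1/2},
\]
and the main terms total
\begin{equation}\label{cubes}
\kappa_\Phi\frac{\N d^{2/3}}{\N d_*}H^{2/3}\sum_{(bc,d)=1}\frac{\beta(b)\overline{\gamma(c)}}{\N(bc)^{1/6}}\prod_{p\mid bc}\left(1-\frac1{\N p}\right).
\end{equation}
Note that $\N d^{2/3}\leq\N d_*$. For fixed $c$, the sum over $b$ is a bounded multiple of the inverse Mellin transform of
\[
\prod_{i\leq j}\hat W_i(s_i)B_i^{s_i}\ \prod_{p\nmid d}\Big(1+\vartheta_p\sum_{i\leq j}\N p^{-s_i-1/6}\Big),
\]
where $\vartheta_p=1$ for $p\mid c$ and $\vartheta_p=1-\N p^{-1}$ otherwise. The Euler product is $\prod_i\zeta(s_i+\frac16)$ times a holomorphic function which is $\lle1$ for $\Re s_i\geq\sigma-\frac16$. As $\beta$ is unbiased, the poles at $s_i=5/6$ are cancelled, and the sum over $b$ is $\lle B^{1/3}$. Summing trivially over $c$ bounds \eqref{cubes} by $\lle H^{2/3}B^{1/3}C^{5/6}$.

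In the remaining terms, $d^2u$ is not a cube. By the decay of $\Psi$ we may assume $\N(d^2u)\leq X^\varepsilon U$. Remove the condition $(b',c')=1$ with $\sum_{l\mid(b',c')}\mu(l)$, so that $b$ and $c$ run independently over multiples of the squarefree element $v=efl$. Separate them in $\Psi$ by Mellin inversion on $\Re z=1/\log X$, where $\hat\Psi(z)/\log X$ is bounded and decays rapidly. We claim that for every non-cube $u'$,
\begin{align}\label{separate}
\sum_{v\mid b}\beta(b)&\left(\frac{\N b}B\right)^{z-1/2}\chi_{b/v}(u')\nonumber\\
&\lle\left(\frac B{\N v}\right)^{1/2}\int_{\Re s_i=\sigma}\prod_{i\leq j}\big|\Lambda_i(s_i,u')\hat W_i(s_i+z-\tfrac12)\big|\,|ds|.
\end{align}
Indeed, the generating series in $b_1,\ldots,b_j$ is
\[
\prod_{p\mid v}\Big(\sum_i\N p^{-s_i}\Big)\prod_{p\nmid v}\Big(1+\chi_p(u')\sum_i\N p^{-s_i}\Big)=E(s)\prod_iL(s_i,u'),
\]
where $E$ is a multiple Dirichlet series which converges absolutely and is $\lle\N v^{-1/2}$ for $\Re s_i\geq\sigma$. Terms of $L(s_i,u')$ with $\N n>B_i$ contribute nothing to the Mellin integral, by the support of $W_i$. So we may replace $L$ by $\Lambda_i$ and then move the contours to $\sigma$. This proves \eqref{separate}.

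Apply \eqref{separate} to both $b$ and $c$, with $u'=d^2u$. The factors $(BC)^{1/2}$ cancel. For each $u$, the remaining sum is
\[
\sum_{e^2f\mid u}\ \sum_{\N l\leq B}\frac{\N e}{\N(efl)}\lle1.
\]
Renaming $u'$ as $u$ and dropping its divisibility by $d^2$ completes the proof.
\end{proof}

The bounds in Lemma \ref{means} grow polynomially in $U$ and in the $s_i$. So when we apply Proposition \ref{transfer}, the factor $X^\varepsilon$ and the integral are absorbed by the symbol $\lle$.

\begin{cor}\label{squares}
Let $\beta$ be unbiased of total length $B$, and put $Q_\beta(H)=\sum_{\N h\leq H}|G_\beta(h)|^2$.
\begin{enumerate}
\item If $\beta$ has a single factor, then $Q_\beta(H)\lle HB+B^2$.
\item If $H\geq B$ and $1\leq Z^{4/3+r/2}\leq B$, then
\[
Q_\beta(H)\lle HB+Z^{2/3}H^{1/3}B^2+Z^{-1/3}H^{2/3}B^{5/3}.
\]
\item Suppose that $H\geq B$, and that after at most three lengths of $\beta$ are omitted, the others have product at most $Y$. Then
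\[
Q_\beta(H)\lle HB+YH^{-2/3}B^{10/3}.
\]
\end{enumerate}
\end{cor}

\begin{proof}
Use Proposition \ref{transfer} with $\gamma=\beta$, $d=1$, and a nonnegative $\Phi$ equal to $1$ on $[0,1]$. Then $U=B^2/H$. The term $H^{2/3}B^{7/6}$ is at most $HB+B^{3/2}$, which is acceptable in each case. It remains to bound the sum over $u$ and multiply by $H$.

For the first part, choose $\Lambda_i=L$. By \eqref{meanc} with $P=1$, the sum is $\lle U$.

For the second, choose every $\Lambda_i=L$ when $q(u)<Z$. There are $\lle ZU^{1/3}$ such $u$, and by convexity they contribute $\lle Z^{1+r/2}U^{1/3}\leq Z^{-1/3}U^{1/3}B$. For the other $u$, choose every $\Lambda_i=L_{B_i}$. We then have a product of two polynomials of length $B$, and we apply Cauchy's inequality and \eqref{meanb}, noting that $U\leq B$.

For the third, choose $L$ for the omitted lengths, and $L_{B_i}\ll B_i^{1/2}$ for the others. By H\"older's inequality and \eqref{meand}, the sum is $\lle YU^{5/3}$.
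\end{proof}

\section{Meromorphic Continuation}

Fix $\eta=10^{-4}$. Let $W_1,\ldots,W_r$ be smooth and supported in $[\frac14,1]$, with $\hat W_i(5/6)=0$. Set
\[
S=S(X_1,\ldots,X_r)=\sum_{n_1,\ldots,n_r}g(n_1\cdots n_r)\prod_{i=1}^rW_i(\N n_i/X_i).
\]
This vanishes unless every $X_i\geq1$.

\begin{prop}\label{box}
With $X=X_1\cdots X_r$, we have $S\lle X^{5/6-\eta/(12r)}$.
\end{prop}

\begin{proof}
Write $X_i=X^{\theta_i}$, and $\theta_{\mathcal I}=\sum_{i\in\mathcal I}\theta_i$ for a set of indices $\mathcal I$. The variables in $\mathcal I$ define an unbiased product sequence $\beta$ of total length $B=X^{\theta_{\mathcal I}}$. Let $A=X/B$, and let $a$ be the product of the other variables. By \eqref{twisted} and Cauchy's inequality,
\begin{equation}\label{cauchy}
|S|^2\lle A\sideset{}{^*}\sum_{\N a\leq A}|G_\beta(a)|^2.
\end{equation}
There are four cases. In each we assume that the earlier ones do not apply.

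\medskip\noindent\emph{Case 1: some $\theta_i\geq3/5$.} Apply \eqref{typeone} to $n_i$. Its main term vanishes, so $S\lle (X/X_i)^{5/4}X_i^{1/2}\leq X^{4/5}$.

\medskip\noindent\emph{Case 2: some $\theta_{\mathcal I}$ lies in $[\frac13+\eta,\frac12-\eta]$.} Use \eqref{cauchy} and the second part of Corollary \ref{squares}, with $H=A$ and $Z=X^{\eta/(2r)}$. This gives
\[
|S|^2\lle X^{5/3}\left(\frac{X^{1/3}}B+Z^{2/3}\Big(\frac BA\Big)^{1/3}+Z^{-1/3}\right)\ll X^{5/3-\eta/(6r)}.
\]

\medskip\noindent\emph{Case 3: some $\theta_{\mathcal I}$ lies in $(\frac12-\eta,\frac12+\eta)$.} By Case 2 and complementation, this interval has on each side a gap of length $\frac16-2\eta$ which contains no subsum. Call $i$ small if $\theta_i<\frac16-2\eta$. Adding or removing one small index cannot carry a subsum across a gap. We may therefore add all small indices to $\mathcal I$, or remove them all, without leaving the interval. Hence the small $\theta_i$ total less than $2\eta$.

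Passing to the complement if necessary, assume $\theta_{\mathcal I}\leq\frac12$. Then $\mathcal I$ has at most three indices that are not small. The third part of Corollary \ref{squares} applies with $Y=X^{2\eta}$.

Before using it we enlarge the family. Let $T=X^{1/15}$. For each of the $\gg T/\log T$ primes with $T<\N p\leq2T$,
\[
G_\beta(a)=G_\beta(ap^3)+\sum_{p\mid b}\beta(b)g(b)\overline{\chi_b(a)}.
\]
The elements $ap^3$ with $a$ squarefree are distinct. Average over $p$, and bound the last sum by \eqref{cubicsieve}, using $\sum_{p\mid b}|\beta(b)|^2\lle B/T$. We obtain
\begin{align*}
\sideset{}{^*}\sum_{\N a\leq A}|G_\beta(a)|^2&\lle T^{-1}Q_\beta(8AT^3)+T^{-1}X^{2/3}B\\
&\lle XT^2+YA^{-2/3}B^{10/3}T^{-3}+T^{-1}X^{2/3}B.
\end{align*}
Since $B\leq X^{1/2}$ and $A\leq X^{1/2+\eta}$, \eqref{cauchy} gives $|S|^2\lle X^{5/3-1/30+2\eta}$.

\medskip\noindent\emph{Case 4: no $\theta_{\mathcal I}$ lies in $[\frac13+\eta,\frac23-\eta]$.} Now call $i$ small if $\theta_i<\frac13-2\eta$, and large otherwise. Again a small index cannot carry a subsum across the gap, so there is a large index. By Case 1, every large $\theta_i$ lies below the gap. It stays below when all small indices are added, so these total less than $3\eta$. There are therefore exactly three large indices. After relabeling,
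\begin{equation}\label{affinerange}
X^{1/3-2\eta}\leq X_1,X_2,X_3\leq X^{1/3+\eta},\qquad X_4\cdots X_r\leq X^{3\eta}.
\end{equation}
This is the range of the imaginary root of $\tilde A_2$. Proposition \ref{affine} below shows that $S\lle X^{5/6-\eta}$ here.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{box} gives $S\ll X^{5/6-8\delta}$. The sum $S$ is a continuous multilinear form in the $W_i$, which range over a Fr\'echet space. By the uniform boundedness principle, the implied constant is $\ll\prod_i\|W_i\|_{C^\ell}$ for some $\ell$.

For $\Re s_i>1$ we have
\[
Z_r(s)\prod_i\hat W_i(s_i)=\int_{[1,\infty)^r}S(X_1,\ldots,X_r)\prod_iX_i^{-s_i}\frac{dX_i}{X_i},
\]
and the right side is holomorphic for $\Re s_i>\frac56-8\delta$. Fix a smooth $V$ supported in $[\frac14,1]$ with $\hat V(0)=1$. Given a point $s'$ of this tube, take
\[
W_i(x)=-\Big(x\frac d{dx}+\frac56\Big)\big(x^{-s_i'}V(x)\big),\qquad \hat W_i(s_i)=(s_i-\tfrac56)\hat V(s_i-s_i').
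\]
This continues $Z_r(s)\prod_i(s_i-\frac56)$ holomorphically to $s'$, with a bound polynomial in $|s'|$ in closed vertical strips.

The same is then true of $(Z_r-Z_r^0)\prod_i(s_i-\frac56)$. When the other variables have large real part, Proposition \ref{patterson} and the remark after it show that $Z_r$ and $Z_r^0$ have the same residue at $s_i=5/6$. By the identity theorem, the product vanishes on each hyperplane $s_i=5/6$ throughout the tube. So $Z_r-Z_r^0$ is holomorphic there, and has polynomial growth by the maximum principle.

Finally, $Z_r(s,\ldots,s)=\sum\tau_r(n)g(n)\N n^{-s}$. Mellin inversion and a shift to $\Re s=\frac56-\delta$ give \eqref{asymptotic}. The pole of $Z_r^0(s,\ldots,s)$ at $5/6$ has order exactly $r$.
\end{proof}

\section{Estimating the Affine Sum}

One estimate remains.

\begin{prop}\label{affine}
In the range \eqref{affinerange}, $S\lle X^{5/6-\eta}$.
\end{prop}

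We begin by approximating the Gauss sum by a short combination of cubic characters. Fix a real smooth $V$ supported in $[\frac14,1]$, now normalized by $\kappa\hat V(5/6)=1$. For $K,D\geq1$, let $\gamma_K(c)=\mu^2(c)V(\N c/K)$, and define
\[
\Theta_K(a)=K^{-5/6}\,\overline{G_{\gamma_K}(a)},\qquad
R_D(a)=\sum_{\substack{d_1\mid a\\ \N d_1\leq D}}\frac{\mu^2(d_1)}{\N d_1}\sum_{\substack{d_2^2\mid a\\ \N d_2\leq D}}\mu(d_2).
\]
Without the truncations, $R_D(a)$ would equal $\rho(a)\mu^2(a)$.

\begin{lemma}\label{approximation}
If $1\leq K\leq A^{2/3}$, then
\[
\sum_{\N a\leq A}\big|g(a)\N a^{-1/6}-R_D(a)\Theta_K(a)\big|^2\lle AK^{-2/3}+A^{2/3}D^{-1/3},
\]
where $a$ runs over all primary elements.
\end{lemma}

The sum of $|g(a)|^2\N a^{-1/3}$ has size $A^{2/3}$. So the approximation is effective once $K$ is somewhat larger than $A^{1/2}$.

\begin{proof}
Let $\|\cdot\|$ denote the $\ell^2$ norm over squarefree $a$ with $\N a\leq A$, and put $\Theta(a)=g(a)\N a^{-1/6}\rho(a)^{-1}$. By \eqref{typeone}, for squarefree $a$ and any length $M\geq1$,
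\[
\Theta_M(a)-\Theta(a)\lle M^{-1/3}\N a^{1/4}.
\]
For $M\asymp A^{3/2}$, this gives $\|\Theta_M-\Theta\|^2\lle A^{1/2}$.

We descend from this length to $K$ by halving. The function $V(x)-2^{5/6}V(2x)$ has Mellin transform vanishing at $5/6$. Choosing $V$ with support in $[\frac12,1]$, as we may, it is supported in $[\frac14,1]$. Hence $\Theta_{2M}-\Theta_M=(2M)^{-5/6}\,\overline{G_\beta}$, where $\beta$ is unbiased and has a single factor of length $2M$. By the first part of Corollary \ref{squares},
\[
\|\Theta_{2M}-\Theta_M\|^2\lle AM^{-2/3}+M^{1/3}.
\]
For $K\leq M\ll A^{3/2}$ this is $\lle AK^{-2/3}+A^{1/2}\ll AK^{-2/3}$. There are $O(\log X)$ steps, so
\begin{equation}\label{telescoped}
\sum_{\N a\leq A}\big|g(a)\N a^{-1/6}-\rho(a)\mu^2(a)\Theta_K(a)\big|^2\lle AK^{-2/3}.
\end{equation}

It remains to replace $\rho\mu^2$ by $R_D$. Write $a=a_1a_2^2a_3^3$ as in Section 2. A squarefree $d_2$ with $d_2^2\mid a$ divides $a_2a_3$. Therefore $\rho(a)\mu^2(a)-R_D(a)$ is $\lle D^{-1}$ if $\N(a_2a_3)\leq D$, and it is always $\lle1$. Also $K^{1/3}\Theta_K$ is a polynomial of length $K$. Applying \eqref{meana} with $Z=1$ and with $Z=D$, we find that
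\[
\sum_{\N a\leq A}|\rho(a)\mu^2(a)-R_D(a)|^2|\Theta_K(a)|^2\lle K^{-2/3}\big(A+A^{1/3}K+D^{-1/3}(AK)^{2/3}\big).
\]
Since $A^{1/3}K\leq A$, this and \eqref{telescoped} prove the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{affine}]
Put $A=X_1$, $B=X/A$ and $Y=X^{3\eta}$. Let $\beta$ be the unbiased product sequence formed from $n_2,\ldots,n_r$, and let $\Phi(x)=x^{1/6}W_1(x)$. Then
\begin{equation}\label{start}
S=A^{1/6}\sum_a\Phi(\N a/A)\,g(a)\N a^{-1/6}\,G_\beta(a).
\end{equation}
We will insert Lemma \ref{approximation} with
\[
K=X^{17/100},\qquad D=X^{1/300}.
\]

To control the error we need the mean square of $G_\beta$ over all $a$. Let $\beta_2$ be the product sequence of the single variable $n_2$. Let $\beta'$ be that of $n_3,\ldots,n_r$, which has total length $M=B/X_2$. By \eqref{twisted},
\[
G_\beta(a)=\sum_m\beta'(m)g(m)\overline{\chi_m(a)}\,G_{\beta_2}(am).
\]
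Cauchy's inequality, the divisor bound and the first part of Corollary \ref{squares} give
\[
\sum_{\N a\leq A}|G_\beta(a)|^2\lle M\,Q_{\beta_2}(AM)\lle M(X+X_2^2)\ll\frac{X^2}{AX_2}.
\]
So replacing $g(a)\N a^{-1/6}$ by $R_D(a)\Theta_K(a)$ in \eqref{start} costs
\begin{equation}\label{error}
\lle XX_2^{-1/2}\big(A^{1/6}K^{-1/3}+D^{-1/6}\big)\ll X^{5/6-1/1800+\eta}.
\end{equation}

After the replacement, open $R_D$ and write $a=dh$, where $d$ is the least common multiple of $d_1$ and $d_2^2$. Then $\N d\leq D^3$, and the coefficients of $R_D$ have total absolute value $\lle D$. The new sum is therefore
\begin{equation}\label{reduced}
\lle A^{1/6}K^{-5/6}D\max_{\N d\leq D^3}|I_d|,
\end{equation}
where $I_d$ is the correlation \eqref{correlation} of $\beta$ and $\gamma_K$, with $H=A/\N d$. The variable $h$ now carries only a smooth weight, so Proposition \ref{transfer} applies, with
\[
U=\N d^3\,BK/A\geq K.
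\]

Choose the full L-function for $n_2$ and $n_3$, and the truncation for $\gamma_K$ and for $n_4,\ldots,n_r$. The latter variables contribute a factor $\ll Y^{1/2}$. By Cauchy's inequality and two applications of \eqref{meanc}, the sum over non-cubes satisfies
\begin{align*}
\sum_u|L(s_2,u)L(s_3,u)L_K(s,u)|&\leq\Big(\sum_u|L(s_2,u)|^2\Big)^{1/2}\Big(\sum_u|L(s_3,u)L_K(s,u)|^2\Big)^{1/2}\\
&\lle UK^{1/3}.
\end{align*}
Since $HU=\N d^2\,BK$, we conclude that
\[
I_d\lle A(BK)^{1/2}+A^{2/3}B^{1/3}K^{5/6}+D^6Y^{1/2}BK^{4/3}.
\]
In the range \eqref{affinerange} the last term is the largest. Hence \eqref{reduced} is
\begin{equation}\label{final}
\lle D^7Y^{1/2}K^{1/2}XA^{-5/6}\leq X^{5/6-1/360+4\eta}.
\end{equation}
As $\eta=10^{-4}$, both \eqref{error} and \eqref{final} are $\lle X^{5/6-\eta}$.
\end{proof}

This settles the last case of Proposition \ref{box}, and with it Theorem \ref{main}.

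\end{document}
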